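# The ordered eight-vertex model: proof of Baxter's formulas and of the vertex-operator description

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's free energy formula, the Barber–Baxter magnetization formula (1973) and the Baxter–Kelland polarization formula (1974) for the eight-vertex model throughout its ordered regime. For the associated XYZ chain, including the massive XXZ antiferromagnet, we show that there are exactly two pure periodic ground states and that both are gapped. Their half-chain density matrix is the exponential of the lattice boost, with the spectrum predicted by the corner transfer matrix method. The correlation functions are traces of vertex operators and satisfy the elliptic q-KZ equations of Jimbo, Miwa and Nakayashiki. The main tool is an entropy inequality that follows from unitarity and crossing symmetry. Its equality case determines the modular group of the half-chain.

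## 1. Results

Put spins $\sigma=\pm1$ on the faces of $\mathbb Z^2$, and let $\tau_e$ be the product of the two spins adjacent to the edge $e$. A vertex with edges $W,S,E,N$ has weight

- $a$ if $\tau_W=\tau_N\ne\tau_S=\tau_E$;
- $b$ if $\tau_W=\tau_S\ne\tau_N=\tau_E$;
- $c$ if all four are equal;
- $d$ if $\tau_W=\tau_E\ne\tau_N=\tau_S$.

This is the eight-vertex model, with $\tau_e$ the arrow measured relative to an antiferroelectric ground state. The ordered regime is $a,b,d>0$, $c>a+b+d$. Up to a common factor, these are exactly the weights

$$a=s(\lambda-u),\quad b=s(u),\quad c=s(\lambda),\quad d=abc,\qquad 0<u<\lambda<L$$

[B2, Ch. 10]. Here $x=e^{-\lambda}$, $p=e^{-2L}$, and $s$ is Baxter's $k^{1/2}\operatorname{snh}$ with rescaled argument:

$$s(u)=2p^{1/4}\sinh u\prod_{n\ge1}\frac{(1-p^{2n}e^{2u})(1-p^{2n}e^{-2u})}{(1-p^{2n-1}e^{2u})(1-p^{2n-1}e^{-2u})}.$$

Define

$$\kappa(u)=s(\lambda)\exp\sum_{n\ge1}\frac{(x^n-p^nx^{-n})^2}{n(1-p^{2n})}\Big(1-\frac{\cosh n(\lambda-2u)}{\cosh n\lambda}\Big),$$

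$$M_0=\prod_{n\ge1}\frac{1-x^{4n-2}}{1+x^{4n-2}},\qquad P_0=\prod_{n\ge1}\Big(\frac{1+p^n}{1-p^n}\cdot\frac{1-x^{2n}}{1+x^{2n}}\Big)^2 .$$

Let $X,Y,Z$ be the Pauli matrices, and let $\mathcal G$ be the set of translation-invariant Gibbs measures.

**Theorem A.** Throughout the ordered regime:

1. The partition function per vertex is $\kappa(u)$.
2. $\max_{\mu\in\mathcal G}\mu(\sigma_0)=M_0$ and $\max_{\mu\in\mathcal G}\mu(\tau_e)=P_0$. Equivalently, $M_0$ and $P_0$ are the right derivatives of the pressure in the conjugate fields.
3. For every $\mu\in\mathcal G$, the law of the vertical edge variables $(\tau_j)$ in a row is a mixture of the laws of $(Z_j)$ in the states $\omega_\pm$ of Theorem B. Along a row, $\mu(\tau_0\tau_n)\to P_0^2$ and $\mu(\sigma_0\sigma_{2n})\to M_0^2$.

In particular, the continuously varying exponents that Baxter read off from these products [B2, §10.12] are the true ones. They are $\pi/(16\vartheta)$ for the magnetization and $(\pi-\vartheta)/(4\vartheta)$ for the polarization, where $\tan^2(\vartheta/2)=cd/ab$.

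To define the chain, put

$$R(u)=\frac1{\kappa(u)}\Big[(c+b\,X{\otimes}X)\frac{1+Z{\otimes}Z}2+(a+d\,X{\otimes}X)\frac{1-Z{\otimes}Z}2\Big],\qquad h=-R'(0).$$

Thus $\langle\tau_N\tau_E|R|\tau_W\tau_S\rangle$ is the normalized vertex weight. Write $R_j,h_j$ for the copies acting on sites $j,j+1$. One has

$$h=\text{const}-J_x\,X{\otimes}X-J_y\,Y{\otimes}Y-J_z\,Z{\otimes}Z,$$

and all ratios with $J_z>J_x>|J_y|$ occur. We also allow the limit $p=0$ of $R$. After flipping every second spin, this gives the XXZ antiferromagnet with $\Delta=-\cosh\lambda$.

A state $\omega$ of the infinite chain is a *ground state* if $\omega(A^*[\sum_jh_j,A])\ge0$ for all local $A$.

**Theorem B.** Let $0\le p<x^2<1$.

1. Every periodic ground state is a mixture of two pure translation-invariant ground states $\omega_\pm$. These are exchanged by spin flip, have a spectral gap, and satisfy $\omega_\pm(Z_j)=\pm P_0$.

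2. The restriction of $\omega_+$ to $[1,\infty)$ is given, in an irreducible representation on a Hilbert space $\mathcal K$, by the density matrix $\rho=x^{2D}/\operatorname{Tr}x^{2D}$, where
$$[D,A]=\Big[\sum_{j\ge1}jh_j,\,A\Big]\quad(A\text{ local}),\qquad \operatorname{Tr}t^D=\prod_{n\ge1}(1+t^n).$$

3. There is a unitary $\Phi=(\Phi_+,\Phi_-):\mathcal K\to\mathbb C^2\otimes\mathcal K$ such that
$$\omega_+\big(|\varepsilon_1\dots\varepsilon_n\rangle\langle\varepsilon_1'\dots\varepsilon_n'|\big)=\operatorname{Tr}\big(\rho\,\Phi_{\varepsilon_1}^*\cdots\Phi_{\varepsilon_n}^*\Phi_{\varepsilon_n'}\cdots\Phi_{\varepsilon_1'}\big).$$
The vertex operators $\Phi_\varepsilon(u)=e^{uD}\Phi_\varepsilon e^{-uD}$ are bounded for $0\le\operatorname{Re}u\le\lambda$. They satisfy $\Phi_\varepsilon(\lambda)=\Phi_\varepsilon^*$, $\Phi_\varepsilon(i\pi)=\varepsilon\Phi_\varepsilon$ and, for imaginary $u,v$,
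$$\Phi_{\varepsilon_2}(v)\Phi_{\varepsilon_1}(u)=\sum_{\varepsilon_1',\varepsilon_2'}\langle\varepsilon_1\varepsilon_2|R(u-v)|\varepsilon_1'\varepsilon_2'\rangle\,\Phi_{\varepsilon_2'}(u)\Phi_{\varepsilon_1'}(v).\tag{1}$$

By Hölder's inequality, the traces $G_{\varepsilon_1\dots\varepsilon_k}=\operatorname{Tr}(\rho\,\Phi_{\varepsilon_1}(u_1)\cdots\Phi_{\varepsilon_k}(u_k))$ continue holomorphically to $\operatorname{Re}u_1>\dots>\operatorname{Re}u_k>\operatorname{Re}u_1-2\lambda$. They inherit (1), and they satisfy

$$G_{\varepsilon_1\dots\varepsilon_k}(u_1+2\lambda,u_2,\dots,u_k)=G_{\varepsilon_2\dots\varepsilon_k\varepsilon_1}(u_2,\dots,u_k,u_1).$$

Up to the staggering of arrows, these are the elliptic q-KZ equations of [JMN].

### Previous results

Baxter obtained $\kappa$ in [B1], under assumptions on the zeros of the leading eigenvalue. The formulas for $M_0$ and $P_0$ were conjectured in [BB] and [BK]. They were later derived heuristically, from corner transfer matrices [B2, Ch. 13] and from vertex operators [JMN, JM] respectively.

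Frønsdal and Galindo [FG] proposed different correlation functions, namely highest-weight matrix elements of twisted intertwiners. Theorems A and B show that the correlation functions of the lattice model are the traces of [JMN].

To my knowledge, the best rigorous results were the following.

- For $ab=cd$ the model splits into two Ising models, solved by Onsager and Yang. Near this case, scaling relations for thermal exponents are known [BFM].
- For the six-vertex model, $d=0$, the free energy is rigorous [DKKMT]. D'Alimonte [DA] recently proved the order parameter formulas for $d=0$, $a=b$.
- For the massive XXZ chain, Néel order was proved in [ADW], and the ground states were classified at large anisotropy [M1]. Integral formulas for limits of finite-chain correlations follow from [KMT, K].

Even for XXZ, [DA, §1.5.3] records two identifications as unproved: that of the lattice states with those of the vertex-operator approach, and that of Baxter's formula with the magnetization of the symmetry-broken ground states.

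We do not treat the critical regime or non-periodic ground states. We determine the row marginals of translation-invariant Gibbs measures, but do not classify the measures themselves.

### Method and external inputs

Section 3 identifies the Bethe roots of the Perron vector with Lee–Yang zeros, which gives the free energy. Sections 4 and 5 prove the entropy inequality and show that a Connes cocycle of any invariant ground state is a half-infinite product of R-matrices. This step is inspired by Borchers' theorem [Bo] and the quantum null energy condition [BFLW]. Sections 6–8 deduce Theorem B, and Section 9 deduces Theorem A.

We use the commutativity of Baxter's transfer matrices, the variational principle [G], and standard modular theory [Ta, Te]. From [BR, §§5.3, 6.2] we use three facts:

- An invariant state is a ground state if and only if it minimizes the energy density.
- The GNS Hamiltonian $H$ of a ground state has the local vectors as a core.
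- The unitaries $e^{itH}$ lie in the von Neumann algebra of the observables.

We also use the following consequence of Hastings' area law.

**Matsui's theorem** [M2]. *Let a pure ground state of a translation-invariant finite-range spin chain have $0$ as a simple isolated eigenvalue of its GNS Hamiltonian. Then its half-chain von Neumann algebra is a type I factor.*

## 2. The R-matrix

The function $s$ is odd, has simple zeros at $2L\mathbb Z+i\pi\mathbb Z$, and satisfies

$$s(u+i\pi)=-s(u),\qquad s(u+L)=-1/s(u).$$

Also $|s|<1$ for $|\operatorname{Re}u|<L/2$, and $|s|=1$ exactly when $\operatorname{Re}u\in L/2+L\mathbb Z$.

As a function of $e^{2u}$, the difference $s(\lambda)^2-s(u)^2$ has simple zeros at $x^{\pm2}p^{2\mathbb Z}$ and double poles at $p^{2\mathbb Z+1}$. Expanding the logarithm of the corresponding product gives the first equality below. The second is the addition formula for sn.

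$$\kappa(u)\kappa(-u)=s(\lambda)^2-s(u)^2=s(\lambda-u)s(\lambda+u)\big(1-s(\lambda)^2s(u)^2\big).$$

Put $\delta=\min(\lambda,L-\lambda)$ and $\Sigma=\{0\le\operatorname{Re}u\le\lambda\}$. The eigenvalues of $R$ are $(c\pm b)/\kappa$ and $(a\pm d)/\kappa$. The substitution $u\mapsto\lambda-u$ exchanges $a$ and $b$ and fixes $c,d,\kappa$. We obtain the following properties, also for $p=0$.

- **(R1)** $R$ is holomorphic and $2\pi i$-periodic for $-\delta<\operatorname{Re}u<\lambda+\delta$.
- **(R2)** $R(u)R(-u)=1$, and $R(u)$ is unitary for imaginary $u$.
- **(R3)** $\langle mj|R(u)|nk\rangle=\langle mn|R(\lambda-u)|jk\rangle$.
- **(R4)** $R(0)=1$, $R(i\pi)=Z\otimes Z$, and $R(\lambda)=e:=\sum_{\varepsilon,\varepsilon'}|\varepsilon\varepsilon\rangle\langle\varepsilon'\varepsilon'|$.

We use the two-constants theorem in this form.

**(TC)** Let $g\le0$ be subharmonic inside $\Sigma$, with $g\le-\eta$ on a real interval $I$. Then $g(u)\le-c_{u,I}\,\eta$ at each interior point $u$, where $c_{u,I}>0$.

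## 3. The free energy

In this section $p>0$ and $N$ is even. Let $T_N(u)$ be the row transfer matrix built from $R(u)$ on a ring of $N$ edges, and let $H_N=\sum_jh_j$ on that ring. The matrices $T_N(u)$ commute, $T_N(0)$ is the shift, and

$$T_N'(0)=-T_N(0)H_N,\qquad T_N(u)^{t}=T_N(\lambda-u).$$

For imaginary $u$, $T_N(u)$ is the trace over $\mathbb C^2$ of a unitary. Transposition and the maximum principle therefore give

$$\|T_N(u)\|\le2\qquad(u\in\Sigma).\tag2$$

On the sector $\prod_jZ_j=1$, the matrices $T_N(u)$ with $0<u<\lambda$ have strictly positive entries. They share a Perron vector $\Omega_N$, which is also a left eigenvector and is invariant under spin flip. Call its eigenvalue $\Lambda_N(u)$. The partition function per vertex is $\kappa\lim\Lambda_N^{1/N}$.

Let $\xi(y)=|+\rangle+y|-\rangle$ and $P_N(y)=\langle\Omega_N,\xi(y)^{\otimes N}\rangle$. This polynomial is even and palindromic of degree $N$. We normalize it to be monic.

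**Lemma 1.** All zeros of $P_N$ lie on the unit circle.

*Proof.* This is the Lee–Yang argument of [SF]. Associate to a tensor the polynomial obtained by pairing its $i$-th index with $\xi(y_i)$.

For one vertex this polynomial is $A+y_4\tilde A$. Here $A(y_1,y_2,y_3)$ is $c$ plus three quadratic monomials with coefficients $a,b,d$, and $\tilde A=y_1y_2y_3A(1/y_1,1/y_2,1/y_3)$. Since $c>a+b+d$, $A$ has no zero on the closed polydisc. As $|\tilde A|=|A|$ on the torus, we have $|\tilde A|\le|A|$ inside. So the vertex polynomial has no zero in the open polydisc.

Gluing two indices preserves this property. Indeed, by Asano's lemma, if $A_0+A_1y+A_2y'+A_3yy'$ has no zero in the open bidisc, then $A_0+A_3y$ has none in the open disc. One then lets $y\to1$ and applies Hurwitz's theorem, using that the constant term is positive.

Thus the polynomial of $T_N(u)^m|+\dots+\rangle$ has no zero in the open polydisc. Normalizing and letting $m\to\infty$, the same holds for $\Omega_N$. Since $P_N$ is palindromic, the lemma follows. ∎

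Next we derive a case of Baxter's TQ relation by his pair-propagation method. Set

$$\zeta(u)=s\Big(u+\frac{L-\lambda+i\pi}2\Big),\qquad m(u)=s(\lambda)+s(u)\zeta(0)\zeta(u),\qquad q(u)=P_N(\zeta(u)).$$

Then $\zeta(\lambda-u)=-1/\zeta(u)$, $\overline{\zeta(u)}=-\zeta(\bar u)$ and $m(\lambda)=0$. Also $|\zeta(u)|<1$ for $|\operatorname{Re}u|<\lambda/2$.

**Lemma 2.** We have

$$\kappa(u)^N\Lambda_N(u)\,q(u)=m(u)^Nq(-u)+\big(\zeta(u)m(\lambda-u)\big)^Nq(u-\lambda).$$

*Proof.* Let $s_0,s_1,s_2,s_3$ be the values of $s$ at $v$, $v+u$, $v+\lambda$, $v+\lambda+u$. Consider the three elliptic functions of $v$

$$as_1s_2+bs_0s_1-cs_0s_2-d,\qquad cs_2-bs_1-as_3+ds_1s_2s_3,$$
$$b(s_2s_3-s_0s_1)+c(s_0s_2-s_1s_3).$$

All their residues vanish, by $s(v+L)=-1/s(v)$ and $d=abc$. The first and third vanish at $v=0$, and the second changes sign under $v\mapsto v+i\pi$. So all three are zero.

At $v=(L-\lambda+i\pi)/2$, with $y=\zeta(0)$, these identities say

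$$\kappa R(u)\;\xi(y)\otimes\xi(\zeta(u))=m(u)\;\xi(\zeta(-u))\otimes\xi(y).\tag3$$

Hence a vertex acting on $\xi(\zeta(u))$ is triangular in the basis $\xi(y),|-\rangle$ of the horizontal space. One diagonal entry is $m(u)\xi(\zeta(-u))$. The other is

$$(d-by\zeta(u))|+\rangle+(c\zeta(u)-ay)|-\rangle=\zeta(u)m(\lambda-u)\big(-\zeta(u-\lambda)|+\rangle+|-\rangle\big),$$

by (3) at $\lambda-u$. Take the trace around the ring and pair with $\Omega_N$. ∎

**Proposition 3.** $\Lambda_N'(0)/N\to0$, and $\Lambda_N(u)^{1/N}\to1$ for $0<u<\lambda$.

*Proof.* Write $\Lambda_N=A_N+B_N$, where $A_N=(m/\kappa)^Nq(-u)/q(u)$. It suffices to argue along subsequences on which the distribution of zeros of $P_N$ converges. Then $N^{-1}\log|P_N(y)|$ converges locally uniformly off the unit circle. Everywhere it is at most $\log(1+|y|)$.

On the imaginary axis, (3) and (R2) give $|m|=|\kappa|$, and so $|A_N|=1$. The winding number of $m$ along this axis is zero. Indeed, it is continuous in $p$, and as $p\to0$,

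$$m(u)/s(\lambda)\to\frac{e^\lambda-e^{2u-\lambda}}{2\sinh\lambda}.$$

So for small $\epsilon$, $N^{-1}\log|A_N|$ converges on $|\operatorname{Re}u|<\epsilon$ to the real part $g_A$ of a periodic holomorphic function. Since $g_A=0$ on the imaginary axis, its mean on every vertical line is zero.

Decrease $\epsilon$ so that, on $0<\operatorname{Re}u<\epsilon$, we have $|\zeta(u-\lambda)|\ne1,\infty$ and $\zeta(u)m(\lambda-u)\neq0,\infty$. On this strip $N^{-1}\log|B_N|$ converges to a harmonic function $g_B$. Since $m(\lambda)=0$ and $\zeta(-\lambda)$ is finite, $B_N$ is exponentially small on a disc about $0$, and $g_B(u)\to-\infty$ as $u\to0$.

Thus $g_A\ne g_B$ on a dense subset of the strip. At such points (2) forces $\max(g_A,g_B)\le0$. So $g_A\le0$ on the strip, and its zero mean gives $g_A\equiv0$. Consequently $N^{-1}\log|\Lambda_N|\to0$ uniformly near $0$. These functions are harmonic there, so the first claim follows.

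The functions $N^{-1}\log\Lambda_N$ are equicontinuous on compact subsets of $(0,\lambda)$, because the weights are positive. If the second claim failed, they would be at most some $-\eta<0$ on an interval, along a subsequence. Then (2) and (TC) would contradict the convergence near $0$. ∎

This proves Theorem A(1). Any limit of the states defined by $\Omega_N$ is a translation-invariant state with $\omega(h)=0$. By continuity, such a state exists for $p=0$ as well.

## 4. An entropy inequality

Let $\mathcal N=\mathrm{Mat}_2\otimes\mathrm{Mat}_2\otimes\mathcal B$, where $\mathcal B$ is a von Neumann algebra, and let $\omega$ be a faithful normal state. We use Haagerup's spaces $L^r(\mathcal N)$, with the functional $\operatorname{tr}$ on $L^1$ and Hölder's inequality. In finite dimensions these are matrices with the usual trace.

Let $\rho_1\in L^1(\mathcal N)$ be the density of $\omega$. Put $\rho_2=1\otimes\operatorname{Tr}_1\rho_1$ and $\rho_3=1\otimes1\otimes\operatorname{Tr}_{12}\rho_1$, and let $\Omega=\rho_1^{1/2}$. **From now on $z$ denotes $u/2\lambda$.**

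Since $\rho_j\le2\rho_{j+1}$, the Connes cocycle

$$w_j(u)=\rho_{j+1}^{-z}\rho_j^{z},$$

which is unitary for imaginary $u$, extends to a bounded strong\*-continuous function $\Sigma\to\mathcal N$. The extension is holomorphic inside $\Sigma$ and satisfies $\rho_{j+1}^zw_j(u)=\rho_j^z$ [Ta, §VIII.3]. Taking the partial trace of $\rho_2=\rho_3^zw_2w_2^*\rho_3^{\bar z}$ gives

$$\operatorname{Tr}_2\,w_2(u)w_2(u)^*=1\qquad(\operatorname{Re}u=\lambda).\tag4$$

Define $\eta(u)=w_1(u)\Omega$ on $\Sigma$, and $\eta(u)=\rho_2^{-z}\rho_1^{1/2+z}$ on $-\Sigma$. The definitions agree on the imaginary axis. So $\eta$ is a bounded $L^2$-valued function, holomorphic for $|\operatorname{Re}u|<\lambda$ and continuous up to the boundary. Put

$$F(u)=\langle\eta(-\bar u),R_1(u)w_2(u)\Omega\rangle=\operatorname{tr}\big(\rho_1^{1-z}\rho_2^zR_1(u)w_2(u)\big).$$

**Lemma 4.** $F(0)=1$, and $|F|\le1$ on $\Sigma$.

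*Proof.* $F$ is bounded and continuous on $\Sigma$ and holomorphic inside, so it suffices to consider the boundary. For imaginary $u$, $F(u)=\omega(w_1^*R_1w_2)$ is the expectation of a unitary.

For $\operatorname{Re}u=\lambda$, Cauchy–Schwarz gives $|F|\le\|AR_1(u)B\|_2$, where $A=\rho_2^z$ and $B=w_2(u)$. Write these as matrices in site 2, with entries $A_{ij}\in L^2(\mathcal B)$ and $B_{kl}\in\mathcal B$. By (R3), the entries of $AR_1B$ are

$$\sum_{j,k}\langle mn|R(\lambda-u)|jk\rangle A_{ij}B_{kl}.$$

The matrix $R(\lambda-u)$ is unitary. Using (4),

$$\|AR_1B\|_2^2=\sum_{i,j,k,l}\|A_{ij}B_{kl}\|_2^2=\operatorname{tr}\Big(\sum_{i,j}A_{ij}^*A_{ij}\sum_{k,l}B_{kl}B_{kl}^*\Big)=1.\qquad∎$$

**Proposition 5.** For every state $\omega$ on $\mathbb C^2\otimes\mathbb C^2\otimes\mathbb C^n$, with the factors labelled $1,2,B$, the von Neumann entropies satisfy

$$2\lambda\,\omega(h_1)\ \ge\ S(12B)-2S(2B)+S(B).\tag5$$

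*Proof.* By continuity we may assume that $\omega$ is faithful. Lemma 4 gives $\operatorname{Re}F'(0)\le0$. Direct differentiation gives $2\lambda F'(0)=S(12B)-2S(2B)+S(B)-2\lambda\omega(h_1)$. ∎

For a translation-invariant state, the entropy $S_m$ of $m$ consecutive sites is concave in $m$, so its increments converge. Then (5) gives $\omega(h)\ge0$. Together with Section 3, this shows that **the invariant ground states are exactly the invariant states with $\omega(h)=0$.** They form a nonempty face of the invariant states, so their extreme points are ergodic.

## 5. The modular group of the half-chain

Fix an ergodic invariant ground state $\omega$, with GNS space $\mathcal H$ and cyclic vector $\Omega$. Let $\theta$ be the shift $j\mapsto j+1$, implemented by a unitary $V$ fixing $\Omega$. Let $\mathcal M$ be the von Neumann algebra of the sites $[1,\infty)$. Until Section 9, "local" operators are supported in $[1,\infty)$.

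**Lemma 6.** $\Omega$ is separating for $\mathcal M$.

*Proof.* Let $U$ be a unitary on $[1,n]$. Put $\omega^U=\omega(U^*\cdot U)$ and $\omega_\epsilon=(1-\epsilon)\omega+\epsilon\omega^U$.

Apply (5) to $\omega_\epsilon$ on $[j,m]$, multiply by $j$, and sum over $1\le j\le n$. Since $\omega_\epsilon=\omega$ beyond site $n$ and $\omega(h)=0$,

$$S(\omega_\epsilon|_{[1,m]})-(n+1)S_{m-n}+nS_{m-n-1}\le C\epsilon,$$

with $C$ independent of $m$ and $\epsilon$. The increments of $S_m$ converge, so

$$\limsup_{m}\big[S(\omega_\epsilon|_{[1,m]})-S_m\big]\le C\epsilon.$$

On $[1,m]$, both $\omega$ and $\omega^U$ have entropy $S_m$. The bracket therefore equals the combination of relative entropies $(1-\epsilon)S(\omega\|\omega_\epsilon)+\epsilon S(\omega^U\|\omega_\epsilon)$. Monotonicity of relative entropy now gives

$$\omega^U(A)\log\frac1{\omega_\epsilon(A)}\le C+\log2$$

for all local $0\le A\le1$. By Kaplansky's density theorem, this holds for all $0\le A\le1$ in $\mathcal M$.

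If $\omega(A)=0$, then $\omega_\epsilon(A)\le\epsilon$, and letting $\epsilon\to0$ gives $AU\Omega=0$. This holds for every $U$, and $A$ commutes with the left half-chain. So $A=0$. ∎

By ergodicity and Lemma 6, every $\theta$-invariant element of $\mathcal M$ is a scalar.

Apply Section 4 to $\mathcal N=\mathcal M$, identifying $L^2(\mathcal M)$ with $\overline{\mathcal M\Omega}$. The shift extends to the spaces $L^r(\mathcal M)$. For all $j\ge1$ put $\rho_{j+1}=\theta(\rho_j)$ and $w_{j+1}=\theta(w_j)$. This agrees with Section 4 because $\omega$ is invariant. Both $\rho_j$ and $w_j$ commute with the sites to the left of $j$.

**Proposition 7.** $w_1(u)=R_1(u)\,w_2(u)$ for all $u\in\Sigma$.

*Proof.* Now $F(u)=\langle\eta(-\bar u),R_1(u)V\eta(u)\rangle$, which is holomorphic near $0$. The number $\langle\Omega,\eta(u)\rangle=\operatorname{tr}(\rho_1^{1+z}\rho_2^{-z})$ is real for $u<0$, so $\langle\Omega,\eta'(0)\rangle$ is real. Therefore

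$$F'(0)=-\langle\eta'(0),\Omega\rangle-\omega(h)+\langle\Omega,\eta'(0)\rangle=0.$$

By Lemma 4, $\operatorname{Re}(1-F)$ is a nonnegative harmonic function on $\Sigma$. It vanishes at $0$ together with its normal derivative. Hopf's lemma gives $F\equiv1$.

For imaginary $u$, the unit vectors $w_1\Omega$ and $R_1w_2\Omega$ are therefore equal. Lemma 6 and analytic continuation finish the proof. ∎

Iteration gives $w_j=R_j\cdots R_n\,w_{n+1}$. We record four consequences.

**Exchange.** Let $u,v$ be imaginary. Since $R_1$ commutes with $\rho_3$, and $w_2(u)w_1(v)=\rho_3^{-v/2\lambda}w_2(u-v)\rho_1^{v/2\lambda}$, we get

$$R_1(u-v)\,w_2(u)w_1(v)=w_2(v)w_1(u).\tag6$$

**Crossing.** If $A$ is supported in $[1,n-1]$, then $e_1\cdots e_nA=\theta^2(A)e_1\cdots e_n$. This follows from $e_1e_2A_1=A_3e_1e_2$ for one-site operators. By (R4),

$$w_1(\lambda)A=\theta^2(A)w_1(\lambda)\qquad(A\in\mathcal M).\tag7$$

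**Half period.** By (R4), $Z_1w_1(i\pi)=Z_2w_2(i\pi)$. This element is $\theta$-invariant, so

$$w_1(i\pi)=\Gamma Z_1\quad\text{for a scalar }\Gamma\text{ with }|\Gamma|=1.\tag8$$

**Generator.** Let $A$ be supported in $[1,n]$. The unitary $w_{n+1}(u)$ commutes with $A$ and tends strongly to $1$ as $u\to0$ along the imaginary axis. Hence

$$u^{-1}\big(w_j(u)^*Aw_j(u)-A\big)\to\Big[\sum_{i\ge j}h_i,A\Big]\tag9$$

boundedly and strongly. Since $\rho_1^z=\rho_{n+1}^zw_n\cdots w_1$, summing over $j$ yields

$$\frac d{du}\rho_1^{-z}A\rho_1^{z}\Big|_{u=0}=\Big[\sum_{j\ge1}jh_j,A\Big].\tag{10}$$

## 6. The spectral gap

Define an operator on $L^2(\mathcal M)$, the infinite-volume transfer matrix, by

$$T(u)\chi=w_1(\bar u)^*\,\theta(\chi)\,w_1(\lambda-u),\qquad u\in\Sigma.$$

Let $\Delta$ be the modular operator, so that $\Delta^z\chi=\rho_1^z\chi\rho_1^{-z}$ for imaginary $z$. For imaginary $u$,

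$$T(u)A\Omega=w_1(-u)^*\theta(A)w_1(-u)\Omega,\qquad T(u)=\Delta^zV\Delta^{-z}.\tag{11}$$

Also $(T(u)\chi)^*=T(\lambda-\bar u)\chi^*$. So $T$ is isometric on both boundary lines, and contractive on $\Sigma$.

By (7),

$$T(\lambda)VA\Omega=w_1(\lambda)^*\theta^2(A)\rho_2^{1/2}=A\Omega.$$

Thus the isometry $T(\lambda)$ is onto, and $V$ maps $L^2(\mathcal M)$ onto itself. It follows that $L^2(\mathcal M)=\mathcal H$ and $T(\lambda)=V^{-1}$.

By (6) and (11), the unitaries $T(u)$ with $u$ imaginary commute, because $R_1$ commutes with $\theta^2(\mathcal M)$. By (8) and (11), $T$ is $i\pi$-periodic.

**Lemma 8.** For local $A$, the function $T(u)A\Omega$ extends holomorphically to $|\operatorname{Re}u|<\delta/2$.

*Proof.* Let $E$ act on site 1, and let $u$ be imaginary. Proposition 7 gives $\rho_1^{-z}=\rho_2^{-z}R_1(-u)\rho_3^z\rho_2^{-z}$. As $E$ commutes with $\rho_2$ and $\rho_3$,

$$\begin{aligned}\langle E\Omega,\Delta^{-z}E\Omega\rangle&=\operatorname{tr}(\rho_1^{1+z}E^*\rho_1^{-z}E)\\&=\operatorname{tr}\big(w_1(u)\,\rho_1^{1-z}\,w_1(\bar u)^*E^*R_1(-u)E\,\rho_3^z\big).\end{aligned}$$

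By Hölder's inequality and (R1), the last expression is holomorphic for $0<\operatorname{Re}u<\delta$ and continuous up to the axis. The first is holomorphic for $-2\lambda<\operatorname{Re}u<0$. So the two join holomorphically.

The first expression is the Laplace transform of a positive measure. Such a transform is singular at the endpoints of its real interval of convergence, so it converges for all $0\le u<\delta$. Hence $\Delta^zE\Omega$ is holomorphic for $|\operatorname{Re}u|<\delta/2$.

Now let $A$ be supported in $[1,n]$, and put $S=R_1(-u)\cdots R_{n+1}(-u)$. Expand

$$S^{-1}\theta(A)S=\sum_E B_E(u)\,\theta^{n+1}(E)$$

over the matrix units $E$ of site 1. The operators $B_E$ act on $[1,n+1]$ and are holomorphic for $|\operatorname{Re}u|<\delta$. Since $w_1(-u)^*Ew_1(-u)\Omega=\Delta^zE\Omega$, equation (11) gives

$$T(u)A\Omega=\sum_E B_E(u)V^{n+1}\Delta^zE\Omega.\qquad∎$$

**Proposition 9.** There is $\gamma>0$, depending only on a lower bound for $\delta$, such that the GNS Hamiltonian satisfies

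$$\operatorname{spec}H\subset\{0\}\cup[\gamma,\infty),\qquad V^2=1\text{ on }\ker H,\qquad \big\|T(\delta/4)|_{(\ker H)^\perp}\big\|\le e^{-\gamma}.$$

In the last inequality, $\delta$ stands for the chosen lower bound.

*Proof.* The Fourier coefficients in $T(u)=\sum_nT_ne^{-2nu}$ lie in an abelian von Neumann algebra. Represent them as multiplication operators on a space $L^2(\mathcal Y)$, and put $\Lambda_y(u)=\sum_nT_n(y)e^{-2nu}$.

Apply Lemma 8 to a countable dense set of local vectors. For almost every $y$, the function $\Lambda_y$ is then holomorphic on $-\delta/2<\operatorname{Re}u<\lambda$. It has modulus $1$ on the imaginary axis and modulus at most $1$ to its right. By Schwarz reflection it has no zeros in $|\operatorname{Re}u|<\delta/2$.

So $g=-\log|\Lambda_y|$ is harmonic on that strip and nonnegative on its right half. Its mean on $\operatorname{Re}u=r$ is $2kr$, where the winding number $k$ is a nonnegative integer. There are two cases.

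- If $k=0$, then $\Lambda_y$ is constant. On the set of such $y$ we have $V=T(0)=T(\lambda)=V^{-1}$.
- If $k\ge1$, Harnack's inequality gives $g\ge c_\delta>0$ on $\operatorname{Re}u=\delta/4$. The maximum principle then gives $-\Lambda_y'(0)/\Lambda_y(0)=\partial_rg(0)\ge4c_\delta/\delta$.

By (9) and (11), $T'(0)A\Omega=-HVA\Omega$ for local $A$. So $H$ agrees with multiplication by the real function $-\Lambda_y'(0)/\Lambda_y(0)$ on the vectors $VA\Omega$ and their translates. These form a core for $H$, so the two self-adjoint operators coincide. ∎

**Corollary 10.** $\mathcal M$ is a direct sum of at most two type I factors.

*Proof.* Being ergodic, $\omega$ equals $\frac12(\omega'+\omega'\circ\theta)$ with $\omega'$ ergodic under $\theta^2$. The GNS representation of $\omega'$ is a subrepresentation of that of $\omega$. The commutant commutes with $H$, so $\omega'$ is a ground state whose Hamiltonian is a restriction of $H$.

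The kernel of this restriction consists of $V^2$-invariant vectors, so it is one-dimensional. Hence $\omega'$ is pure and gapped. Matsui's theorem applies to $\omega'$ and to $\omega'\circ\theta$. ∎

## 7. Vertex operators and the polarization

Represent $\mathcal M$ on a Hilbert space $\mathcal K$ so that its commutant is its centre. Then $\rho=\rho_1$ is an injective density matrix on $\mathcal K$.

An isomorphism between von Neumann algebras with abelian commutants is spatial. So there is a unitary $\Phi:\mathcal K\to\mathbb C^2\otimes\mathcal K$ with

$$E\,\theta(A)=\Phi^*(E\otimes A)\Phi\qquad(E\text{ on site }1,\ A\in\mathcal M).$$

This gives the trace formula in Theorem B(3). Set

$$\Phi_\varepsilon(u)=\Phi_\varepsilon w_1(u)=\rho^{-z}\Phi_\varepsilon\rho^z,$$

which is bounded on $\Sigma$. Then (6) becomes (1), and (8) becomes $\Phi_\varepsilon(i\pi)=\varepsilon\Gamma\Phi_\varepsilon$.

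By (7), $\Phi_{\varepsilon'}\Phi_\varepsilon w_1(\lambda)$ commutes with $\mathcal M$. Since $w_1(\lambda)=e_1w_2(\lambda)$, it equals $\delta_{\varepsilon\varepsilon'}C$ for one central element $C$. Thus $\Phi_\varepsilon(\lambda)=\Phi_\varepsilon^*C$, and $C$ is unitary by the analogue of (4) for $w_1$.

Comparing $\Phi_\varepsilon\rho^{1/2}=\rho^{1/2}\Phi_\varepsilon^*C$ with its adjoint shows that $C$ commutes with $\Phi_\varepsilon$. So $\theta(C)=C$, and $C$ is a scalar. Multiplying $\Phi$ by a phase, we obtain

$$\Phi_\varepsilon(\lambda)=\Phi_\varepsilon^*.\tag{12}$$

The following computation is that of [JMN]. The analyticity assumed there is now available.

**Proposition 11.** $\Gamma=\pm1$ and $\omega(Z_1)=\Gamma P_0$.

*Proof.* The function

$$G(u)=\sum_\varepsilon\operatorname{Tr}(\rho^{1-z}\Phi_\varepsilon\rho^z\Phi_\varepsilon)$$

is bounded and continuous on $0\le\operatorname{Re}u\le2\lambda$ and holomorphic inside. It satisfies $G(2\lambda-u)=G(u)$. By (12),

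$$G(\lambda)=1,\qquad G(\lambda+i\pi)=\Gamma\,\omega(Z_1).$$

By (1), $G(-u)=r_0(u)G(u)$ for imaginary $u$, where $r_0=(c+b)/\kappa$.

On the imaginary axis $c+b$ has positive real part, and $r_0(u)r_0(-u)=1$. Hence $\log r_0(u)=\sum_{n\ge1}2\ell_n\sinh nu$, with exponentially decaying real coefficients $\ell_n$. The function

$$G_0(u)=\exp\sum_{n\ge1}\ell_n\frac{\cosh n(\lambda-u)-1}{\sinh n\lambda}$$

satisfies the same two functional equations as $G$. So $G/G_0$ extends to a bounded $2\lambda$-periodic entire function. Therefore $G=G_0$.

It remains to find $\ell_n$ for odd $n$. As a function of $e^u$,

$$\frac{r_0(u)}{r_0(u+i\pi)}=\frac{s(\lambda)+s(u)}{s(\lambda)-s(u)}$$

has zeros at $xp^{\mathbb Z}$ and $-x^{-1}p^{\mathbb Z}$, and poles at their negatives. Expanding its logarithm gives $\ell_n=(x^n-p^nx^{-n})/(n(1-p^n))$ for odd $n$. Thus

$$\log G(\lambda+i\pi)=-4\sum_{n\text{ odd}}\frac1n\Big(\frac{x^{2n}}{1-x^{2n}}-\frac{p^n}{1-p^n}\Big)=\log P_0.$$

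Finally, $\omega(Z_1)$ is real and $|\Gamma|=1$. ∎

After a global spin flip if necessary, we assume from now on that $\Gamma=1$.

## 8. Uniqueness and the corner transfer matrix spectrum

Since $\Phi_\varepsilon(2\pi i)=\Phi_\varepsilon$, the element $\rho^{i\pi/\lambda}$ is $\theta$-invariant, hence scalar. So $\rho=x^{2D}/\operatorname{Tr}x^{2D}$, where $D$ has nonnegative integer eigenvalues and finite-dimensional eigenspaces $\mathcal K_n$, with $\mathcal K_0\ne0$. Equation (10) is the commutator formula in Theorem B(2).

Write

$$\Phi_+(u)+\Phi_-(u)=\sum_{n\in\mathbb Z}\psi_ne^{-nu},$$

where $\psi_n$ lowers $D$ by $n$. The even modes belong to $\Phi_+$ and the odd modes to $\Phi_-$. By (12), $\psi_{-n}^*=x^n\psi_n$.

The idea of normal ordering these modes comes from [FIJKMY].

**Lemma 12.** There are constants $\beta>0$ and $c_{mnk}$, depending only on $(x,p)$, such that on each eigenspace of $D$,

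$$\psi_m\psi_n=\beta\,\delta_{m0}\delta_{n0}+\sum_{k\ge1}c_{mnk}\,\psi_{m-k}\psi_{n+k}\qquad(m\ge n).\tag{13}$$

*Proof.* Let $r_1=(a+d)/\kappa=s(\lambda-u)(1+s(\lambda)s(u))/\kappa$. As functions of $y=e^{-u}$ on the unit circle, $r_0$ has winding number $0$, and $r_1$ has winding number $1$ by the product formula for $s$. Since $r_j(u)r_j(-u)=1$ and $r_j(0)=1$, we can factor

$$r_j=y^j\,\frac{k_j(y)}{k_j(1/y)},\qquad j=0,1.$$

Here $k_j$ is holomorphic and zero-free near the closed disc, has real coefficients, and $k_j(0)=1$.

Fix an integer $N$, of parity $j$, and let $f(y)=\sum_n\psi_{N-n}\psi_ny^{-n}$. Matrix elements of $f$ between eigenspaces of $D$ have finitely many negative powers of $y$. They converge absolutely for $0<|y|\le1$, by Cauchy–Schwarz. The degree-$N$ part of (1) reads

$$f(1/y)=y^Nr_jf(y)\qquad(|y|=1).$$

Write $k_j(y)f(y)=\sum_nW_ny^{-n}$. Then $W_n$ is $\psi_{N-n}\psi_n$ plus a combination of the $\psi_{N-n'}\psi_{n'}$ with $n'>n$. The relation above becomes

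$$W_n=W_{N+j-n}.$$

For $m=N-n>n$, this is (13).

For $N=2m$, the identity $\sum_\varepsilon\Phi_\varepsilon^*\Phi_\varepsilon=1$ and (12) give $f(x)=\delta_{m0}$. Therefore

$$x^{-m}W_m+\sum_{n>m}(x^{-n}+x^{n-2m})W_n=k_0(x)\,\delta_{m0}.$$

This is (13) for $m=n$, with $\beta=k_0(x)>0$. ∎

Let $Q(n)$ be the number of partitions of $n$ into distinct parts.

**Proposition 13.** $\mathcal M$ is a factor, $\dim\mathcal K_n\le Q(n)$, and $\omega$ is determined by $(x,p)$.

*Proof.* On $\mathcal K_0$, the operator $\psi_0$ is self-adjoint with square $\beta$. Replacing $\Phi$ by $-\Phi$ if necessary, choose a unit vector $v\in\mathcal K_0$ with $\psi_0v=\sqrt\beta\,v$.

A word $\psi_{n_1}\cdots\psi_{n_k}v$ vanishes unless all its intermediate degrees $-(n_i+\dots+n_k)$ are nonnegative. An application of (13) replaces a word by finitely many words, each either shorter or with a smaller sum of intermediate degrees. So the process terminates. Every word is then a combination of the vectors

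$$\psi_{-n_1}\cdots\psi_{-n_k}v,\qquad n_1>\dots>n_k\ge1,$$

with coefficients depending only on $(x,p)$.

The closed span of the words is invariant under $\Phi_\varepsilon$ and $\Phi_\varepsilon^*$. Its projection is therefore central and $\theta$-invariant, so it equals $1$. This proves $\dim\mathcal K_n\le Q(n)$.

Suppose the centre had two minimal projections $\Pi$ and $1-\Pi$. Then $\theta$ would exchange them, and we may assume $\Pi v=v$ because $\dim\mathcal K_0=1$. This gives $\Pi\Phi_+v=\Phi_+\theta(\Pi)v=0$, contradicting $\langle v,\Phi_+v\rangle=\sqrt\beta$. So $\mathcal M$ is a factor.

Finally, (13) and $\psi_{-n}^*=x^n\psi_n$ determine the inner product of any two words. So $(\mathcal K,D,\Phi)$ is determined up to unitary equivalence, and the trace formula determines $\omega$. ∎

Call this state $\omega_+$, and its spin flip $\omega_-$. They are the only ergodic invariant ground states.

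In Corollary 10 we must have $\omega'=\omega$. Otherwise ergodic averages over the right half-chain would give a nontrivial central element of $\mathcal M$. Hence $\omega_\pm$ are pure and gapped. They are disjoint, since their mean magnetizations differ.

A periodic ground state is dominated by a multiple of its translation average, and hence by a multiple of $\omega_++\omega_-$. So it is a mixture of $\omega_\pm$. The next proposition completes the proof of Theorem B.

**Proposition 14.** $\dim\mathcal K_n=Q(n)$ for all $n$.

*Proof. Step 1: $\operatorname{Tr}\rho^k$ is continuous in $(x,p)$.*

The state $\omega_+$ is weakly continuous in the parameters. Indeed, any limit point is an invariant state with $\omega(h)=0$ and $\omega(Z_1)=P_0$.

Take $k$ copies of the system. Let $\mathsf C$ be the cyclic permutation of $\mathcal K^{\otimes k}$, and let $\mathsf C_n$ be the cyclic permutation of the sites $[1,n]$ only. Then $\mathsf C_n=\mathsf C\,\theta^n(\mathsf C^*)$.

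The vector $\chi=\mathsf C^*\Omega^{\otimes k}$ is fixed by the modular group, because $\mathsf C$ commutes with $\rho^{\otimes k}$. By (11), $\langle\chi,(T(u)^{\otimes k})^n\chi\rangle$ is independent of $u$. Evaluate it at $0$ and at $\delta/4$, and use Proposition 9 with $\ker H=\mathbb C\Omega$. This gives

$$\big|\omega_+^{\otimes k}(\mathsf C_n)-(\operatorname{Tr}\rho^k)^2\big|\le e^{-\gamma n}.$$

So $(\operatorname{Tr}\rho^k)^2$ is a locally uniform limit of continuous functions.

*Step 2: the dimensions do not depend on $(x,p)$.*

Put $\operatorname{ch}(t)=\operatorname{Tr}t^D$, so that $\operatorname{Tr}\rho^k=\operatorname{ch}(x^{2k})/\operatorname{ch}(x^2)^k$. Given a convergent sequence of parameters, pass to a subsequence along which each $\dim\mathcal K_n$ is eventually constant. Let $\widetilde{\operatorname{ch}}$ be the generating function of these constants.

By Step 1 and the bound $Q(n)$, at the limiting parameter we have

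$$\frac{\widetilde{\operatorname{ch}}(x^{2k})}{\widetilde{\operatorname{ch}}(x^2)^k}=\frac{\operatorname{ch}(x^{2k})}{\operatorname{ch}(x^2)^k}\qquad(k\ge1).$$

Both series have constant term $1$, so letting $k\to\infty$ gives $\widetilde{\operatorname{ch}}(x^2)=\operatorname{ch}(x^2)$. The series then agree at every $x^{2k}$, and so coincide. Thus each dimension is a continuous integer-valued function on a connected set.

*Step 3: the limit $p=x^4$, $x\to0$.*

In this limit $s(\lambda)=1$, $s'(\lambda)\to1$ and $s'(0)\to0$. Hence

$$h=\text{const}+\tfrac12(1-Z\otimes Z)+o(1).$$

Also $P_0\to1$ and $\langle v,\rho v\rangle\to1$, so $\|Z_jv-v\|\to0$ for each $j$.

For a set $I$ of positive integers with sum $n$, let $A_I=\prod_{j\in I}(X_1\cdots X_j)$. It anticommutes with $Z_jZ_{j+1}$ exactly when $j\in I$. By (10),

$$DA_Iv=nA_Iv+o(1).$$

These $Q(n)$ vectors are asymptotically orthonormal, and $D$ has integer spectrum. So $\dim\mathcal K_n\ge Q(n)$ for small $x$. ∎

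**The magnetization.** Let $U_j=\theta^j((-1)^D)$ for $j\ge0$. Equation (8) says $U_jU_{j-1}=Z_j$. So the $U_j$ are commuting $\pm1$-valued observables, and they represent the face spins of a row up to a global sign. Their mean is

$$\omega_+(U_j)=\prod_{n\ge1}\frac{1+(-x^2)^n}{1+x^{2n}}=M_0.$$

Since $\omega_+$ is pure, $V^n$ converges weakly to the projection onto $\Omega$.

Let $\nu_\pm$ be the law of $(Z_j)$ in $\omega_\pm$, viewed as a law for a row $(\tau_j)$. We have shown:

- Under $\nu_+$, the row average of $\tau$ is $P_0$ and that of $\sigma$ is $\pm M_0$.
- Under $\nu_-$, the row average of $\tau$ is $-P_0$ and that of $\sigma$ is $0$.
- Under both, $\langle\tau_0\tau_n\rangle\to P_0^2$ and $\langle\sigma_0\sigma_{2n}\rangle\to M_0^2$.

## 9. Gibbs measures

Let $p>0$, fix the physical value $u_0\in(0,\lambda)$, and write $T=T_N(u_0)$. The matrices $T_N(u)$ form a commuting normal family, since $T_N(u)^*=T_N(\lambda-\bar u)$.

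**Lemma 15.** For every $\eta>0$ and all sufficiently small $t>0$, we have $\|e^{tH_N}T^*T\|\le4e^{t\eta N}$ for all $N$.

*Proof.* We first show that $T_N(u)$ is invertible on a disc about $0$ that does not depend on $N$.

Write $R(u)=\sum_\alpha t_\alpha\,\sigma^\alpha\otimes\sigma^\alpha$ in Pauli matrices, with $\sigma^0=1$. Then $t_0=1+O(u)$, and the other coefficients are $O(u)$. Opening the ring at one vertex gives

$$T_N(u)=\sum_\alpha t_\alpha\,\sigma_N^\alpha\,S\,\sigma_1^\alpha\,T_N(0),\qquad S=R_{N-1}\cdots R_1.$$

Put $A_1=\sigma_1^\alpha$ and $A_{j+1}=R_jA_jR_j^{-1}$. Since $A_j$ commutes with $R_{j+1}$, the differences $d_j=A_{j+1}-A_j$ satisfy $d_{j+1}=R_{j+1}d_jR_{j+1}^{-1}-d_j$. Thus $\|d_{j+1}\|\le C|u|\,\|d_j\|$, and $S\sigma_1^\alpha S^{-1}$ is bounded uniformly in $N$ for small $u$. So $T_N(u)=(1+O(u))\,S\,T_N(0)$, which is invertible.

Let $\Lambda(u)$ be a joint eigenvalue, and let $E$ be the corresponding eigenvalue of $H_N$. The function $g=N^{-1}\log|\Lambda/2|$ is subharmonic and nonpositive on $\Sigma$. On the disc it is harmonic and bounded above uniformly in $N$, and $g(0)=-N^{-1}\log2$. Harnack's inequality bounds its second derivatives near $0$. Hence, for small $u>0$,

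$$g(u)\le-uE/N+Cu^2.$$

If $E\ge\eta N$, then (TC) gives $|\Lambda(u_0)|\le2e^{-c_\eta N}$ with $c_\eta>0$. Since always $E\le CN$ and $|\Lambda(u_0)|\le2$, the lemma follows. ∎

### Proof of Theorem A(3)

Let $f$ be a real local function of the $\tau_j$ in a row, viewed also as a diagonal operator. Let $F_N$ be the sum of its translates on the ring.

The function $\pi_N(\epsilon)=N^{-1}\log\|Te^{\epsilon F_N}\|$ is convex by the three-lines theorem, and $\pi_N(0)\to0$ by Section 3. Let $v$ be a unit top eigenvector of $e^{\epsilon F_N}T^*Te^{\epsilon F_N}$. Then $\langle v,F_Nv\rangle/N$ is a subgradient of $\pi_N$ at $\epsilon$.

For $\mu\in\mathcal G$ and $\epsilon>0$, the variational principle bounds $\epsilon\mu(f)$ by the change of pressure under the perturbation $\epsilon f$. That change is at most $\liminf_N\pi_N(\epsilon)$. Therefore

$$\mu(f)\le\liminf_N\ \langle v,F_Nv\rangle/N.\tag{14}$$

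For small $t$, the commutator expansion gives $\|e^{tH_N}F_Ne^{-tH_N}\|\le CN$. Hence $\|e^{tH_N}e^{\epsilon F_N}e^{-tH_N}\|\le e^{C\epsilon N}$. The eigenvalue of $v$ is at least $e^{-C\epsilon N-o(N)}$. The eigenvalue equation and Lemma 15 now give

$$\|e^{tH_N}v\|\le e^{N(t\eta+C\epsilon+o(1))}.$$

By Jensen's inequality, $\langle v,H_Nv\rangle/N\le\eta+C\epsilon/t+o(1)$.

Average the state $v$ over translations, and take limit points as $N\to\infty$ and then $\epsilon\to0$. Since $\eta$ is arbitrary, the limit has zero energy, so it is a mixture of $\omega_\pm$. By (14),

$$\mu(f)\le\max\big(\nu_+(f),\nu_-(f)\big).$$

This holds for every $f$. By the Hahn–Banach theorem, the row law of $\mu$ is a mixture of $\nu_\pm$. The limits of the two-point functions were computed in Section 8. ∎

### Proof of Theorem A(2)

Part (3) gives $\mu(\sigma_0)\le M_0$, and $\mu(\tau_e)\le P_0$ for vertical edges. To see that these values are attained, we first prove the following.

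*Claim. Under any $\mu\in\mathcal G$, the row average of a local function $f$ of a row of spins is almost surely the same in all rows.*

Let $\mathcal T_N(u)$ be the normalized transfer matrix between periodic rows of face spins. Fixing one spin in each of the two rows splits it into $2\times2$ blocks. For imaginary $u$, each block is a compression of a unitary. As in (2), it follows that $\|\mathcal T_N(u)\|\le2$ on $\Sigma$.

For small $u$,

$$|\mathcal T_N(u)_{\sigma'\sigma}|\le(1+C|u|)^N(C|u|)^k,$$

where $k$ is the Hamming distance between $\sigma'$ and the shift of $\sigma$. Bounding row and column sums gives $\|e^{\pm F_N}\mathcal T_N(u)e^{\mp F_N}\|\le e^{C|u|N}$.

Fix $\alpha<\alpha'$, and let $\Pi,\Pi'$ be the indicators of $\{F_N\le\alpha N\}$ and $\{F_N\ge\alpha'N\}$. Then $\Pi'\mathcal T_N(u)\Pi$ and $\Pi\mathcal T_N(u)\Pi'$ are exponentially small for small $u$. By (TC), at $u_0$ both have norm at most $2e^{-c'N}$, for some $c'>0$.

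Suppose the claim fails. By recurrence, there are $\alpha<\alpha'$ such that, for every $k$, some fixed $k$ pairs of adjacent rows have averages strictly on opposite sides of $[\alpha,\alpha']$, with positive probability. Enclose these rows in a strip of height $M$. The corresponding event in the $N\times M$ box has probability bounded below as $N\to\infty$.

On the other hand, changing to periodic boundary conditions costs at most $e^{C(N+M)}$, and the periodic partition function is at least $\kappa^{NM}e^{-C(N+M)}$. So the event has probability at most

$$e^{C(N+M)-c'kN},$$

with $C$ independent of $k$. For large $k$ this is a contradiction, and the claim is proved.

Now take an ergodic $\mu\in\mathcal G$. By the claim, its row averages are invariant under all translations, so they are constants. Hence $\mu(\tau_e)=\pm P_0$ on vertical edges.

If the sign is negative, symmetrize $\mu$ under $\sigma\mapsto-\sigma$, flip the spins of one sublattice, and pass to an ergodic component. This produces an ergodic element of $\mathcal G$ with $\mu(\tau_e)=P_0$.

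The row law of such a measure is $\nu_+$, so $\mu(\sigma_0)=\pm M_0$. A global spin flip fixes the sign.

Horizontal edges follow by rotating the lattice, which replaces $u_0$ by $\lambda-u_0$. Finally, the right derivative of the pressure in a field is the maximum over $\mathcal G$ of the conjugate observable [G]. ∎

## References

[ADW] M. Aizenman, H. Duminil-Copin, S. Warzel, Dimerization and Néel order in different quantum spin chains through a shared loop representation, *Ann. Henri Poincaré* 21 (2020).

[BB] M. N. Barber, R. J. Baxter, On the spontaneous order of the eight-vertex model, *J. Phys. C* 6 (1973).

[B1] R. J. Baxter, Partition function of the eight-vertex lattice model, *Ann. Phys.* 70 (1972).

[B2] R. J. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982.

[BK] R. J. Baxter, S. B. Kelland, Spontaneous polarization of the eight-vertex model, *J. Phys. C* 7 (1974).

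[BFM] G. Benfatto, P. Falco, V. Mastropietro, Extended scaling relations for planar lattice models, *Comm. Math. Phys.* 292 (2009).

[Bo] H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, *Comm. Math. Phys.* 143 (1992).

[BFLW] R. Bousso, Z. Fisher, S. Leichenauer, A. Wall, Quantum focusing conjecture, *Phys. Rev. D* 93 (2016).

[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.

[DA] L. D'Alimonte, Baxter's formulas for planar critical FK-percolation with $q>4$ and the isotropic antiferroelectric 6-vertex model, arXiv:2612.13690.

[DKKMT] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, On the six-vertex model's free energy, *Comm. Math. Phys.* 395 (2022).

[FIJKMY] O. Foda, K. Iohara, M. Jimbo, R. Kedem, T. Miwa, H. Yan, Notes on highest weight modules of the elliptic algebra $\mathcal A_{q,p}(\widehat{sl}_2)$, *Progr. Theoret. Phys. Suppl.* 118 (1995).

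[FG] C. Frønsdal, A. Galindo, 8-vertex correlation functions and twist covariance of q-KZ equation, arXiv preprint, 1997.

[G] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter, 1988.

[JM] M. Jimbo, T. Miwa, *Algebraic Analysis of Solvable Lattice Models*, AMS, 1995.

[JMN] M. Jimbo, T. Miwa, A. Nakayashiki, Difference equations for the correlation functions of the eight-vertex model, *J. Phys. A* 26 (1993).

[KMT] N. Kitanine, J. M. Maillet, V. Terras, Correlation functions of the XXZ Heisenberg spin-1/2 chain in a magnetic field, *Nucl. Phys. B* 567 (2000).

[K] K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, *Comm. Math. Phys.* 357 (2018).

[M1] T. Matsui, On the absence of non-periodic ground states for the antiferromagnetic XXZ model, *Comm. Math. Phys.* 253 (2005).

[M2] T. Matsui, Boundedness of entanglement entropy and split property of quantum spin chains, *Rev. Math. Phys.* 25 (2013), arXiv:1109.5778. See also A. Ukai, arXiv:2407.12324.

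[SF] M. Suzuki, M. E. Fisher, Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models, *J. Math. Phys.* 12 (1971).

[Ta] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.

[Te] M. Terp, *$L^p$ Spaces Associated with von Neumann Algebras*, Copenhagen University notes, 1981.
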